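\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}
\begin{document}

\bigbreak\centerline{\bf A Pigeonhole Argument for Jets and a Direct Proof of}
\centerline{\bf the Finite Generation of the Canonical Ring}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigbreak\noindent{\sc Abstract.} We give a short proof that the
canonical ring of a projective manifold of general type is finitely
generated. We work on the total space of the anticanonical bundle,
where pluricanonical sections of all degrees are holomorphic
functions. A pigeonhole argument for their jets supplies a weight for
H\"ormander's estimate, and Skoda's division theorem finishes the
proof. No induction on the dimension is needed.

\bigbreak\centerline{\bf Table of Contents}

\medbreak\noindent\S1. Three Classical $L^2$ Theorems

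\smallbreak\noindent\S2. Pluricanonical Sections as Functions on the
Anticanonical Bundle

\smallbreak\noindent\S3. Reduction of Finite Generation to
Approximate Achievement of Stable Vanishing Orders

\smallbreak\noindent\S4. A Pigeonhole Argument for Jets

\smallbreak\noindent\S5. Proof of Approximate Achievement by
Separating a Point from the Zero Section

\smallbreak\noindent\S6. Remarks on the R\^ole of the Canonical
Bundle and on Pairs

\bigbreak The purpose of these notes is to prove the following
theorem by a direct argument.

\bigbreak\noindent{\it Main Theorem.} If a complex projective
manifold $X$ of dimension $n$ is of general type, that is, if $K_X$
is big, then the ring $\bigoplus_{m\geq 0}\Gamma(X,mK_X)$ is a
finitely generated ${\mathbb C}$-algebra.

\bigbreak\noindent(A compact manifold of general type which is not
projective is bimeromorphic to a projective one with the same
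canonical ring, so projectivity is no restriction.)

\medbreak The theorem was proved through the minimal model program in
[Birkar-Cascini-Hacon-McKernan 2010] and [Hacon-McKernan 2010], and
an analytic approach was given in [Siu 2006]. The simplest proof we
know of in the literature is that of [Cascini-Lazi\'c 2012], which
builds on [Lazi\'c 2009]. It is an induction on the dimension for
multigraded adjoint rings. It needs log resolutions, a lifting theorem
for sections on a hypersurface, a non-vanishing theorem based on
Nakayama's decomposition, diophantine approximation, and the
rationality of several polytopes. None of these occurs below. Apart
from Kodaira's lemma and basic facts of several complex variables, we
use only the three $L^2$ theorems stated in \S1. The inductive proofs
also yield minimal models and multigraded rings, which we do not
treat.

\medbreak Our starting point is that of [Siu 2006]. From there we take
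the infinite sum $\Phi$ of fractional powers of pluricanonical
sections, and the idea that Skoda's theorem gives finite generation
once $\Phi$ is controlled by finitely many sections. In [Siu 2006] the
control sought is exact, and is pursued one subvariety at a time. We
ask only for control up to an arbitrarily small power of one fixed
section, and we obtain it at all points by the same construction.
Other borrowed ideas are credited where they appear.

\medbreak The $L^2$ theorems are collected in \S1. In \S2 we pass to
the total space of $-K_X$ and recall a standard lower bound for
pluricanonical sections, in which a fixed section $\sigma$ is lost. In
\S3 we show that it suffices to improve the loss from $|\sigma|$ to
$|\sigma|^\delta$. The improvement is carried out in \S4 and \S5,
which contain the new part of the argument. In \S6 we extend the proof
to pairs.

\bigbreak\noindent{\it Notations.} Manifolds are connected, and
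$n\geq1$. We put $R_m=\Gamma(X,mK_X)$ and $R=\bigoplus_{m\geq0}R_m$.
We fix a Hermitian inner product on each $R_m$, declare different
$R_m$ orthogonal, and write $\|\cdot\|$ for the norm on $R$. A
possibly singular metric of a line bundle is written $e^{-\psi}$, and
is called semipositive if its local weights $\psi$ are
plurisubharmonic. The Lebesgue measure in coordinates $z$ is $dV(z)$.
The letters $C$ and $c$ denote positive constants which may change
from line to line. They never depend on the points $x$ and $y$ under
consideration.

\bigbreak

\bigbreak\noindent{\bf \S1. Three Classical $L^2$ Theorems}

\bigbreak\noindent(1.1) {\it Theorem (Solution of $\dbar$;
[H\"ormander 1965], [Demailly 1982]).} Let $Y$ be a Stein or
projective manifold of dimension $d$, and let $L$ be a line bundle on
$Y$ with a semipositive metric $e^{-\psi}$. Let $\chi$ be a smooth
real function on $Y$ and $B$ a positive number such that, as currents,
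$$
\sqrt{-1}\,\partial\chi\wedge\dbar\chi\leq B\,\ddbar\psi .
$$
Let $Z$ be a closed set containing the support of $d\chi$, and let
$\eta$ be an $L$-valued holomorphic $d$-form near $Z$ with
$\int_Z|\eta|^2e^{-\psi}<\infty$. Then there is an $L$-valued
$(d,0)$-form $u$ on $Y$ with
$$
\dbar u=\dbar\chi\wedge\eta,\qquad
\int_Y|u|^2e^{-\psi}\leq B\int_Z|\eta|^2e^{-\psi}.
$$

\medbreak\noindent This is the usual estimate for a semipositive
metric. The hypothesis on $\chi$ says that $\dbar\chi$ has squared
length at most $B$ with respect to the curvature.

\bigbreak\noindent(1.2) {\it Theorem (Division; [Skoda 1972], [Skoda
1978], [Demailly 1982]).} Let $Y$ be a Stein manifold of dimension
$d$, and let $L$ be a line bundle on $Y$ with a smooth semipositive
metric $e^{-\psi}$. Let $g=(g_1,\ldots,g_p)\not\equiv0$ be a tuple of
holomorphic functions, and let $s$ be an $L$-valued holomorphic
$d$-form with $\int_Y|s|^2|g|^{-2(d+2)}e^{-\psi}<\infty$. Then
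$s=\sum_i g_ih_i$ for some $L$-valued holomorphic $d$-forms $h_i$ with
$\int_Y|h_i|^2|g|^{-2(d+1)}e^{-\psi}<\infty$.

\bigbreak\noindent(1.3) {\it Theorem (Extension from a Point;
[Ohsawa-Takegoshi 1987]).} For each ball $\Omega\subset{\mathbb C}^n$
there is a constant $C$ with the following property. If $\psi$ is
plurisubharmonic on $\Omega$ and $\psi(x)>-\infty$, then some
holomorphic function $f$ on $\Omega$ satisfies $|f(x)|^2=e^{\psi(x)}$
and $\int_\Omega|f|^2e^{-\psi}dV\leq C$.

\bigbreak\noindent(1.4) {\it Remark on Functions and Flat Volume
Forms.} Call a smooth positive volume form $\mu$ on $Y$ {\it flat} if
the logarithm of its density in holomorphic coordinates is
pluriharmonic. Such a $\mu$ is a flat metric of $-K_Y$, and functions
are $(-K_Y)$-valued forms of top degree. Hence (1.1) and (1.2) apply
to functions, with $\psi$ a plurisubharmonic function and with all
integrals taken against $\mu$. We will also use the fact that a
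holomorphic function defined off a proper analytic subset extends
across it if it is locally $L^2$ there.

\bigbreak

\bigbreak\noindent{\bf \S2. Pluricanonical Sections as Functions on
the Anticanonical Bundle}

\bigbreak The following lemma is well known (compare [Demailly 1992]
and [Siu 1998]). We include its proof.

\bigbreak\noindent(2.1) {\it Lemma (Peak Sections).} There are a very
ample line bundle $A$ on $X$ with a smooth metric, a smooth volume
form $dV_X$, and a constant $C$ with the following property. For every
line bundle $L$ with a semipositive metric $e^{-\psi}$ and every
$x\in X$ with $\psi(x)>-\infty$, there is $\tau\in\Gamma(X,L+A)$ such
that
$$
|\tau(x)|^2e^{-\psi(x)}=1,\qquad\int_X|\tau|^2e^{-\psi}dV_X\leq C.
$$

\medbreak\noindent{\it Proof.} Choose finitely many coordinate balls
$\{|z|<5\}$ such that the balls $\{|z|<1\}$ cover $X$. For each of
them fix a smooth function $0\leq\chi\leq1$ which equals $1$ on
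$\{|z|\leq2\}$ and is supported in $\{|z|\leq3\}$. For $x$ in
$\{|z|<1\}$ put $\lambda_x=n\chi\log|z-z(x)|^2$, extended by zero to
$X$. This function is plurisubharmonic on $\{|z|<2\}$, and elsewhere
it is bounded in $C^2$ independently of $x$. So we can choose a line
bundle $A'$ with a smooth metric $e^{-\varphi}$, so positive that
$A=K_X+A'$ is very ample and
$$
\ddbar(\varphi+\lambda_x)\geq\sqrt{-1}\,\partial\chi\wedge\dbar\chi
$$
for all the balls and all $x$. Fix a frame of $A$ over each ball.

\medbreak Given $L$ and $x$, trivialize $L$ over the ball. By (1.3) on
$\{|z|<4\}$ we get a local section $\eta$ of $L+A$ for which
$|\eta(x)|^2e^{-\psi(x)}=1$ and $\int|\eta|^2e^{-\psi}dV_X\leq C$.
Apply (1.1) to $L+A'$ with the weight $\psi+\varphi+\lambda_x$ and
with $Z=\{2\leq|z|\leq3\}$. We obtain $u$ with
$\dbar u=\dbar\chi\wedge\eta$ and
$\int_X|u|^2e^{-\psi-\lambda_x}dV_X\leq C$. Near $x$ the section $u$
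is holomorphic and $e^{-\psi-\lambda_x}$ is not integrable, so
$u(x)=0$. Since $\lambda_x\leq C$, the section $\tau=\chi\eta-u$ has
the required properties. Q.E.D.

\bigbreak\noindent(2.2) {\it The Total Space and the Function $r$.}
As $K_X$ is big, Kodaira's lemma gives an integer $a\geq1$ and a
nonzero section $\sigma$ of $aK_X-A$. We measure $\sigma$ with a
smooth metric for which $|\sigma|\leq1$. Fix a nonempty affine open
set $U\subset X$ on which $\sigma$ has no zero. Since $A$ is very
ample, the positive multiples of $aK_X$ have no base point in $U$.

\medbreak Let $\pi:T\to X$ be the total space of $-K_X$, and let $Y$
be $\pi^{-1}(U)$ with the zero section removed. Then $Y$ is an affine,
hence Stein, manifold of dimension $n+1$, and $T-Y$ is a proper
analytic subset of $T$. Local coordinates $z$ on $X$ give coordinates
$(z,w)$ on $T$, where $w$ is the coefficient of
$\partial/\partial z_1\wedge\cdots\wedge\partial/\partial z_n$. A
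section $s(z)(dz_1\wedge\cdots\wedge dz_n)^m$ of $mK_X$ defines the
function $s(z)w^m$ on $T$. In this way we regard $R$ as a ring of
holomorphic functions on $T$. Conversely, the Taylor expansion in $w$
of a holomorphic function on a neighborhood of the whole zero section
has its term of degree $m$ in $R_m$. (This point of view is classical;
see [Grauert 1962].)

\medbreak For an orthonormal basis $\{s^{(m)}_i\}$ of $R_m$ put
$S_m=\bigl(\sum_i|s_i^{(m)}|^2\bigr)^{1/2}$. At each point of $T$ this
is the maximum of $|s|$ over the unit ball of $R_m$. Define $r\geq0$
on $T$ by
$$
r^2=\sum_{j=1}^\infty\gamma_j\,S_{aj}^{\,2/(aj)}=|w|^2\,\Phi(z).
$$
Here the numbers $\gamma_j>0$ are taken so small that the series
converges locally uniformly on $T$, and with all derivatives locally
uniformly on $Y$. Then $r$ is continuous, $\log r$ is plurisubharmonic
on $T$, and $r$ is smooth and positive on $Y$. The function $\Phi$ is
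that of [Siu 2006], except that we use only degrees divisible by $a$,
and $1/\Phi$ is a semipositive metric of $K_X$. The quotient
$$
b_m=\frac{S_m}{r^m}
$$
is constant on the fibers of $Y$, and we view it as a function on $U$.

\bigbreak\noindent(2.3) {\it Lemma.} There are positive constants
$C_m$ and $c_m$ such that on $U$
$$
b_m\leq C_m\quad(m\geq1),\qquad\qquad b_m\geq c_m|\sigma|\quad(m\geq a).
$$

\medbreak\noindent{\it Proof.} In this proof constants may depend on
$m$. If $s\in R_m$ and $\|s\|\leq1$, then $s^a\in R_{am}$ has bounded
norm, so $|s|^a\leq CS_{am}\leq Cr^{am}$. This is the first
inequality.

\medbreak For the second, let $x\in U$ and apply (2.1) to $(m-a)K_X$
with the metric $\Phi^{-(m-a)}$. Because $\Phi$ is bounded relative to
a smooth metric, the resulting section $\tau$ has bounded $L^2$ norm
for smooth metrics. Hence $s=\sigma\tau\in R_m$ has $\|s\|\leq C$. In
a fixed finite set of relatively compact charts we have
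$$
|s(x)|^2\geq c\,|\sigma(x)|^2\,\Phi(x)^{m-a}\geq
c\,|\sigma(x)|^2\,\Phi(x)^m,
$$
again because $\Phi$ is bounded. Q.E.D.

\bigbreak\noindent(2.4) {\it The Volume Form.} A change of coordinates
on $X$ multiplies both $w$ and $dz_1\wedge\cdots\wedge dz_n$ by the
Jacobian determinant. Therefore
$$
d\mu=|w|^{-4}\,dV(z,w)
$$
is well defined off the zero section. It is flat, and near every point
of $T$ it dominates a smooth positive volume form. With
$\vartheta=\arg w$ we have on $Y$
$$
d\mu=r^{-3}\,dr\,d\vartheta\,d\nu,\qquad{\rm where}\quad
d\nu=\Phi\,dV(z).\leqno{(2.4.1)}
$$
The measure $\nu$ on $X$ has a continuous density, which is positive
on $U$. A sufficiently small negative power of a nonzero holomorphic
function is locally integrable, so we can fix $\kappa>0$ with
$$
\int_X|\sigma|^{-\kappa}\,d\nu<\infty.\leqno{(2.4.2)}
$$
Since $|\sigma|\leq1$, the same holds for every smaller exponent.

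\bigbreak

\bigbreak\noindent{\bf \S3. Reduction of Finite Generation to
Approximate Achievement of Stable Vanishing Orders}

\bigbreak In the language of [Siu 2006], the stable vanishing orders
are precisely achieved when some finite sum $b_1+\cdots+b_M$ has a
positive lower bound. Lemma (2.3) gives the lower bound $c|\sigma|$.
We will prove the following intermediate statement. It is a weak
analog of the partial $C^0$ estimate of K\"ahler geometry (compare
[Donaldson-Sun 2014]).

\bigbreak\noindent(3.1) {\it Theorem (Approximate Achievement).} For
every $\delta>0$ there are an integer $M$ and a constant $c>0$ such
that
$$
b_1+\cdots+b_M\geq c\,|\sigma|^\delta\quad{\rm on}\ U.
$$

\bigbreak\noindent(3.2) {\it Proof of the Main Theorem from (3.1).}
Take $M$ from (3.1) for $\delta=\kappa/(2n+6)$. Let
$g=(g_1,\ldots,g_p)$ be the union of orthonormal bases of
$R_1,\ldots,R_M$. The set $D=\{r<1\}$ is an open neighborhood of the
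zero section of $T$. Its intersection with $Y$ is Stein, being a
sublevel set of a continuous plurisubharmonic function on a Stein
manifold. By (3.1) and (2.3),
$$
c\,r^M|\sigma|^\delta\leq|g|\leq C\quad{\rm on}\ D\cap Y.
$$
Let $s\in R_m$ with $m\geq(n+3)M+2$. Then $|s|\leq C_sr^m$, and
(2.4.1) and (2.4.2) give
$$
\int_{D\cap Y}\frac{|s|^2\,d\mu}{|g|^{2(n+3)}}\leq
C_s'\int_0^1r^{2m-2(n+3)M-3}\,dr\int_X|\sigma|^{-\kappa}\,d\nu<\infty.
$$
By (1.2) with $d=n+1$ we can write $s=\sum_ig_ih_i$ with $h_i$
holomorphic on $D\cap Y$. Because $|g|$ is bounded, each $h_i$ is
square integrable for $\mu$, and so extends holomorphically to $D$.
Let $h_{i,j}\in R_j$ be the term of degree $j$ in its Taylor expansion
along the zero section. Comparing terms of degree $m$, we get
$$
s=\sum_ig_i\,h_{i,\,m-\deg g_i}.
$$
By induction on $m$, the ring $R$ is generated by the
finite-dimensional spaces $R_j$ with $j\leq(n+3)M+1$. Q.E.D.

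\bigbreak

\bigbreak\noindent{\bf \S4. A Pigeonhole Argument for Jets}

\bigbreak We want to approximate a section of degree $m$, to order $k$
at a point $y$ of $T$, by a sum of sections of degree at least $2m$.
The obvious way of doing so multiplies the norm by $|\sigma|^{-k}$. By
spreading this cost over many doublings of the degree, we find one
doubling which costs only $|\sigma|^{-1}$.

\bigbreak\noindent(4.1) {\it Proposition.} For every integer $k\geq a$
there are an integer $M$ and a constant $C$ with the following
property. Let $y\in Y$ with $r(y)=1$, and let $x=\pi(y)$. Then there
is an integer $m$ with $k\leq m\leq M/2$ such that for every
$s\in R_m$ one can find $s'\in R_{2m}\oplus\cdots\oplus R_M$ with
$$
s-s'\in{\mathfrak m}_{T,y}^k,\qquad\|s'\|\leq C\,|\sigma(x)|^{-1}\|s\|.
$$

\medbreak\noindent{\it Proof.} The space of jets
${\mathcal O}_{T,y}/{\mathfrak m}_{T,y}^k$ has dimension
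$N=\binom{n+k}{n+1}$. Put
$$
p=kN,\qquad m_i=2^ik\quad(0\leq i\leq p),\qquad M=(k+1)m_p.
$$
Let $E_i$ be the image, in the space of jets, of the closed unit ball
of $R_{m_i}\oplus\cdots\oplus R_M$. Then
$E_0\supset E_1\supset\cdots\supset E_p$. We claim that, for some
$C\geq1$,
$$
E_0\subset C\,|\sigma(x)|^{-k}E_p.\leqno{(4.1.1)}
$$
By (2.3) there is $v\in R_{m_p}$ with $v(y)=1$ and
$\|v\|\leq C|\sigma(x)|^{-1}$. For $s\in R_j$ with $m_0\leq j<m_p$,
the element
$$
s\,\bigl(1-(1-v)^k\bigr)
$$
has the same jet as $s$. Its terms have degrees
$j+m_p,\ldots,j+km_p$, all between $m_p$ and $M$. Its norm is at most
$C|\sigma(x)|^{-k}\|s\|$, since only finitely many multiplication maps
between finite-dimensional spaces are involved. Sections of degree
$j\geq m_p$ need no replacement. Summing over $j$ proves (4.1.1).

\medbreak It follows that all the $E_i$ span the same complex vector
space, of dimension at most $N$. Each $E_i$ is the unit ball of a
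Hermitian norm on this space, namely the quotient norm. Taking volumes
in this space, we get from (4.1.1)
$$
\prod_{i=0}^{p-1}\frac{{\rm vol}\,E_i}{{\rm vol}\,E_{i+1}}
=\frac{{\rm vol}\,E_0}{{\rm vol}\,E_p}
\leq\bigl(C|\sigma(x)|^{-k}\bigr)^{2N}.
$$
Since $p=kN$, for some $i<p$ the $i$-th factor is at most
$C^2|\sigma(x)|^{-2}$. Diagonalize the Hermitian forms of $E_i$ and
$E_{i+1}$ simultaneously. The semi-axes of $E_i$, measured in the norm
of $E_{i+1}$, are all at least $1$, and the product of their squares
is the $i$-th factor. So each of them is at most $C|\sigma(x)|^{-1}$,
which means that $E_i\subset C|\sigma(x)|^{-1}E_{i+1}$. Take $m=m_i$.
Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S5. Proof of Approximate Achievement by
Separating a Point from the Zero Section}

\bigbreak\noindent(5.1) {\it Idea of the Construction.} To bound
$b_1(x)+\cdots+b_M(x)$ from below, we need a function in
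$R_1\oplus\cdots\oplus R_M$ which equals $1$ at $y$ and whose norm is
not too large. The differences $s-s'$ from (4.1) vanish to order $k$
at $y$, so their power with the small exponent $(n+1)/k$ already gives
a non-integrable weight there. Close to the zero section, however, the
terms $s'$ are negligible. Thus the weight is under control on a shell
which separates $y$ from the zero section. We cut off the constant
function $1$ along this shell and correct it by solving a $\dbar$
equation. All losses enter with the small exponent, and this is what
turns $|\sigma|$ into $|\sigma|^\delta$.

\medbreak Using sections of high vanishing order as a weight is the
concentration method of [Shokurov 1985], and the separation argument
is in the spirit of the Koll\'ar-Shokurov connectedness theorem.
Paying for a cut-off function with the curvature of a convex function
is a familiar device from proofs of the Ohsawa-Takegoshi theorem. It
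has recently been applied on $X$ itself to bound Lelong numbers of
metrics with minimal singularities; see [Cao-P\u aun 2026], which
develops an argument of [OpenAI 2026].

\bigbreak\noindent(5.2) {\it Choice of Constants.} We now prove (3.1).
Given $\delta>0$, fix $\varepsilon>0$ and then an integer $k\geq a$
such that
$$
\varepsilon\leq\min\Bigl(\frac12,\,\frac\delta5,\,\frac\kappa{10}\Bigr),
\qquad k\varepsilon\geq n+1.
$$
Let $M$ be given by (4.1). Fix $x\in U$ and a point $y\in Y$ over $x$
with $r(y)=1$, and let $m$ be the integer which (4.1) attaches to $y$.
Note that $1/m\leq\varepsilon$. As $m$ ranges over a finite set, the
constants of (2.3) for $b_m$ can be taken independent of $x$.

\medbreak Let $f=(s_i)$ be an orthonormal basis of $R_m$, so that
$|f|=b_mr^m$. Let $f'=(s_i')$ be given by (4.1), and put $F=f-f'$. The
tuple $F$ vanishes to order at least $k$ at $y$. It is not identically
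zero, because $f'$ has no term of degree $m$. By (4.1) and (2.3) there
is a constant $C_0\geq1$, independent of $x$, such that the number
$$
\Lambda=C_0\,|\sigma(x)|^{-1}
$$
satisfies, everywhere on $Y$,
$$
b_m\leq\Lambda,\qquad|f'|\leq\Lambda\max\bigl(r^{2m},r^M\bigr).
\leqno{(5.2.1)}
$$
From now on the dependence on $x$ is recorded through $\Lambda$, and
$|\sigma|$ denotes the function on $U$.

\bigbreak\noindent(5.3) {\it The Cut-Off Function and the Weight.}
Define on $Y$ the smooth function
$$
t=\log\frac{\Lambda r^{2m}}{|f|}=\log\frac{\Lambda r^m}{b_m}.
$$
By (5.2.1) we have $t(y)\geq0$. Fix once and for all a smooth function
$\chi_0:{\mathbb R}\to[0,1]$ which equals $0$ on $(-\infty,-2]$ and
$1$ on $[-1,\infty)$. Put
$$
\chi=\chi_0(t),\qquad Z=\{-2\leq t\leq-1\},
$$
$$
\psi=\varepsilon\log|F|^2+\varepsilon\log\bigl(|f|^2+\Lambda^2r^{4m}\bigr).
$$
Then $\chi=1$ near $y$, and $d\chi$ is supported in $Z$.

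\medbreak The functions $\alpha=\log|f|^2$ and
$\beta=\log(\Lambda^2r^{4m})$ are smooth and plurisubharmonic on $Y$,
and $\beta-\alpha=2t$. Direct differentiation gives
$$
\ddbar\log(e^\alpha+e^\beta)=
\frac{e^\alpha\ddbar\alpha+e^\beta\ddbar\beta}{e^\alpha+e^\beta}
+\frac{\sqrt{-1}\,\partial t\wedge\dbar t}{\cosh^2t}.
$$
Since $\log|F|^2$ is also plurisubharmonic, so is $\psi$. Since
$\chi_0'(t)\cosh t$ is bounded,
$$
\sqrt{-1}\,\partial\chi\wedge\dbar\chi\leq C\,\ddbar\psi.
\leqno{(5.3.1)}
$$
Finally, (5.2.1) and $2m\leq M$ show that both $|F|^2$ and
$|f|^2+\Lambda^2r^{4m}$ are at most $4\Lambda^2(1+r)^{2M}$. As
$\varepsilon\leq\frac12$, we get
$$
e^\psi\leq C\Lambda^{4\varepsilon}(1+r)^{2M}.\leqno{(5.3.2)}
$$

\bigbreak\noindent(5.4) {\it Estimates on the Shell.} On $Z$ we have
$r^m=e^tb_m/\Lambda\leq1$. So (5.2.1) gives
$|f'|\leq\Lambda r^{2m}=e^t|f|\leq\frac12|f|$ there. Using (2.3), we
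find on $Z$
$$
|F|\geq\frac12|f|,\qquad
|f|=\frac{e^t\,b_m^2}{\Lambda}\geq\frac{c\,|\sigma|^2}{\Lambda},
$$
and therefore
$$
e^{-\psi}\leq C|f|^{-4\varepsilon}\leq
C\Lambda^{4\varepsilon}|\sigma|^{-8\varepsilon}\quad{\rm on}\ Z.
\leqno{(5.4.1)}
$$
In each fiber of $Y$ the set $\{t\geq-2\}$ is $\{r\geq r_0\}$, where
$r_0^m=e^{-2}b_m/\Lambda\leq1$. Since $1/m\leq\varepsilon$,
$$
\int_{r_0}^\infty r^{-3}\,dr
=\frac12\Bigl(\frac{e^2\Lambda}{b_m}\Bigr)^{2/m}
\leq C\Lambda^{2\varepsilon}|\sigma|^{-2\varepsilon}.\leqno{(5.4.2)}
$$
We now integrate over $U$ by (2.4.1). Because
$10\varepsilon\leq\kappa$, the estimates (5.4.1), (5.4.2) and (2.4.2)
yield
$$
\int_Y\chi^2\,d\mu\leq C\Lambda^{2\varepsilon},\qquad
\int_Ze^{-\psi}\,d\mu\leq C\Lambda^{6\varepsilon}.\leqno{(5.4.3)}
$$

\bigbreak\noindent(5.5) {\it Solution of the $\dbar$ Equation.} By
(5.3.1) and (5.4.3) we may apply (1.1) on $Y$, in the form (1.4), with
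$\eta=1$. We obtain a function $u$ with
$$
\dbar u=\dbar\chi,\qquad\int_Y|u|^2e^{-\psi}\,d\mu\leq
C\Lambda^{6\varepsilon}.
$$
Near $y$ the function $u$ is holomorphic, and $e^{-\psi}$ is at least
a positive multiple of ${\rm dist}(\cdot,y)^{-2k\varepsilon}$. This is
not integrable at $y$, because $k\varepsilon\geq n+1=\dim Y$. Hence
$u(y)=0$. The function $G=\chi-u$ is thus holomorphic on $Y$, and by
(5.3.2) and (5.4.3) it satisfies
$$
G(y)=1,\qquad\int_Y\frac{|G|^2\,d\mu}{(1+r)^{2M}}\leq
C\Lambda^{10\varepsilon}.\leqno{(5.5.1)}
$$

\bigbreak\noindent(5.6) {\it Return to Pluricanonical Sections.} The
function $r$ is continuous on $T$, so (5.5.1) shows that $G$ is $L^2$
near every point of $T$. Hence $G$ extends holomorphically to $T$, and
$G=\sum_{j\geq0}G_j$ with $G_j\in R_j$. By (2.4.1) and Parseval's
formula on the circles in the fibers, the integral in (5.5.1) equals
$$
2\pi\sum_{j\geq0}\ \int_0^\infty\frac{r^{2j-3}\,dr}{(1+r)^{2M}}\
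\int_U\frac{|G_j|^2}{r^{2j}}\,d\nu .
$$
The integral in $r$ diverges unless $2\leq j\leq M$, so all other
$G_j$ vanish. For each remaining $j$ the integral over $U$ is the
square of a norm on $R_j$. This norm does not depend on $x$ and is
equivalent to $\|\cdot\|$. Therefore
$\|G_j\|\leq C\Lambda^{5\varepsilon}$. Evaluating at $y$, where $r=1$,
we get
$$
1=|G(y)|\leq\sum_{j=1}^M\|G_j\|\,b_j(x)\leq
C\Lambda^{5\varepsilon}\sum_{j=1}^Mb_j(x).
$$
Since $\Lambda=C_0|\sigma(x)|^{-1}$ and $5\varepsilon\leq\delta$, it
follows that $\sum_{j=1}^Mb_j(x)\geq c\,|\sigma(x)|^\delta$, with $M$
and $c$ independent of $x\in U$. This proves (3.1), and by (3.2) the
Main Theorem. Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S6. Remarks on the R\^ole of the Canonical
Bundle and on Pairs}

\bigbreak\noindent(6.1) {\it Where the Canonical Bundle Is Used.} The
section ring of a big line bundle need not be finitely generated
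[Zariski 1962], yet (2.2), (2.3) and (4.1) hold for any big line
bundle. The canonical bundle enters only through the volume form $\mu$
of (2.4). Its flatness allows us to apply the $L^2$ theorems to
functions, with no auxiliary ample twist to be removed afterwards. Its
local lower bound makes $L^2$ functions extend to $T$. The
integrability (2.4.2) of its transverse part controls the shell.

\medbreak The passage to a suitable multiple of $K_X$, which in other
proofs comes from non-vanishing and diophantine approximation, comes
here from the pigeonhole argument (4.1). That a count of jets should
be able to do this was suggested by the use of local volumes to bound
Cartier indices in [Xu-Zhuang 2021] and [Han-Qi-Zhuang 2025]. No
result of those papers is used.

\medbreak A volume form with the same three properties exists for
pairs, which gives the following extension.

\bigbreak\noindent(6.2) {\it Theorem.} Let $X$ be a projective
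manifold, and let $\Delta$ be a ${\mathbb Q}$-divisor with simple
normal crossings and coefficients in $[0,1)$. If $K_X+\Delta$ is big,
then $\bigoplus_{m\geq0}\Gamma(X,\lfloor m(K_X+\Delta)\rfloor)$ is
finitely generated.

\medbreak\noindent{\it Proof.} Choose $q\geq1$ with $q\Delta$
integral, and put $L=q(K_X+\Delta)$. The ring in question is a graded
domain, so it is finitely generated if its Veronese subring
$\bigoplus_m\Gamma(X,mL)$ is. Replace $K_X$ by $L$ in the definitions
of $R_m$, $\sigma$, $T$ and $r$, and choose $U$ disjoint from
$\Delta$. Then (2.3) and (4.1) hold with the same proofs.

\medbreak Let $h$ be a local equation of $q\Delta$, and let $w$ be the
fiber coordinate on $T$ defined by the frame
$h^{-1}(dz_1\wedge\cdots\wedge dz_n)^q$ of $L$. Put
$$
d\mu=|w|^{-2-2/q}\,|h|^{-2/q}\,dV(z,w),\qquad
d\nu=\Phi^{1/q}\,|h|^{-2/q}\,dV(z).
$$
Both are independent of the choices of $z$ and $h$. The form $\mu$ is
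flat on $Y$, and near every point of $T$ it dominates a smooth
positive volume form. The density of $\nu$ is integrable to some power
greater than $1$, so (2.4.2) holds by H\"older's inequality. Formula
(2.4.1) holds with $r^{-1-2/q}$ in place of $r^{-3}$.

\medbreak This last change affects three integrals in $r$. The one in
(3.2) still converges. The one in (5.4.2) becomes
$\frac q2r_0^{-2/q}\leq\frac q2r_0^{-2}$, so the same bound holds. The
one in (5.6) converges only if $1/q<j<M+1/q$, which forces
$1\leq j\leq M$. The rest of \S3 and \S5 is unchanged. Q.E.D.

\bigbreak\noindent(6.3) {\it Remark on Arbitrary Kodaira Dimension.}
By Theorem 5.2 of [Fujino-Mori 2000] and resolution of singularities,
a Veronese subring of the canonical ring of any projective manifold of
positive Kodaira dimension is isomorphic to a Veronese subring of a
ring as in (6.2). With this known reduction, (6.2) gives the finite
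generation of the canonical ring without the assumption of general
type.

\bigbreak\noindent{\it References}

\medbreak\noindent[Birkar-Cascini-Hacon-McKernan 2010] C. Birkar, P.
Cascini, C. Hacon, and J. McKernan, Existence of minimal models for
varieties of log general type. {\it J. Amer. Math. Soc.} {\bf 23}
(2010), 405--468.

\medbreak\noindent[Cao-P\u aun 2026] J. Cao and M. P\u aun, Human
variations on AI mathematics, arXiv:2611.03225.

\medbreak\noindent[Cascini-Lazi\'c 2012] P. Cascini and V. Lazi\'c,
New outlook on the Minimal Model Program, I. {\it Duke Math. J.} {\bf
161} (2012), 2415--2467.

\medbreak\noindent[Demailly 1982] J.-P. Demailly, Estimations $L^2$
pour l'op\'erateur $\dbar$ d'un fibr\'e vectoriel holomorphe
semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete.
{\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 15} (1982), 457--511.

\medbreak\noindent[Demailly 1992] J.-P. Demailly, Regularization of
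closed positive currents and intersection theory. {\it J. Algebraic
Geom.} {\bf 1} (1992), 361--409.

\medbreak\noindent[Donaldson-Sun 2014] S. Donaldson and S. Sun,
Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry.
{\it Acta Math.} {\bf 213} (2014), 63--106.

\medbreak\noindent[Fujino-Mori 2000] O. Fujino and S. Mori, A
canonical bundle formula. {\it J. Differential Geom.} {\bf 56} (2000),
167--188.

\medbreak\noindent[Grauert 1962] H. Grauert, \"Uber Modifikationen und
exzeptionelle analytische Mengen. {\it Math. Ann.} {\bf 146} (1962),
331--368.

\medbreak\noindent[Hacon-McKernan 2010] C. Hacon and J. McKernan,
Existence of minimal models for varieties of log general type II. {\it
J. Amer. Math. Soc.} {\bf 23} (2010), 469--490.

\medbreak\noindent[Han-Qi-Zhuang 2025] J. Han, L. Qi, and Z. Zhuang,
Boundedness in general type MMP, preprint 2025.

\medbreak\noindent[H\"ormander 1965] L. H\"ormander, $L^2$ estimates
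and existence theorems for the $\dbar$ operator. {\it Acta Math.} {\bf
113} (1965), 89--152.

\medbreak\noindent[Lazi\'c 2009] V. Lazi\'c, Adjoint rings are
finitely generated, arXiv:0905.2707.

\medbreak\noindent[Ohsawa-Takegoshi 1987] T. Ohsawa and K. Takegoshi,
On the extension of $L^2$ holomorphic functions. {\it Math. Z.} {\bf
195} (1987), 197--204.

\medbreak\noindent[OpenAI 2026] OpenAI, Minimal metrics and interior
injectivity for nef adjoints, preprint 2026.

\medbreak\noindent[Shokurov 1985] V.~V. Shokurov, A nonvanishing
theorem. {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 49} (1985),
635--651.

\medbreak\noindent[Siu 1998] Y.-T. Siu, Invariance of plurigenera.
{\it Invent. Math.} {\bf 134} (1998), 661--673.

\medbreak\noindent[Siu 2006] Y.-T. Siu, A general non-vanishing
theorem and an analytic proof of the finite generation of the
canonical ring, arXiv:math/0610740.

\medbreak\noindent[Skoda 1972] H. Skoda, Application des techniques
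$L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions
holomorphes avec poids. {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 5}
(1972), 545--579.

\medbreak\noindent[Skoda 1978] H. Skoda, Morphismes surjectifs de
fibr\'es vectoriels semi-positifs. {\it Ann. Sci. \'Ecole Norm. Sup.}
{\bf 11} (1978), 577--611.

\medbreak\noindent[Xu-Zhuang 2021] C. Xu and Z. Zhuang, Uniqueness of
the minimizer of the normalized volume function. {\it Camb. J. Math.}
{\bf 9} (2021), 149--176.

\medbreak\noindent[Zariski 1962] O. Zariski, The theorem of
Riemann-Roch for high multiples of an effective divisor on an
algebraic surface. {\it Ann. of Math.} {\bf 76} (1962), 560--615.

\end{document}
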